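\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dett}{{\det}_2}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Adj}{Adj}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Global dynamics of the complex Benjamin--Ono equation]{Blow-up and soliton resolution for the complex-valued Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the global dynamics of complex-valued solutions of the Benjamin--Ono equation with Schwartz data on the line. A non-real eigenvalue of the Lax operator forces blow-up in finite time. Under a generic spectral condition, every solution that does not blow up resolves into solitons and a free wave. For small data this alternative holds without any condition, and we locate the blow-up region, up to exponentially thin layers, in terms of one complex number. In particular, arbitrarily small data can blow up, so the local theorem of Ionescu and Kenig has no global version.
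\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

We study complex-valued solutions of the Benjamin--Ono equation on the line,
\begin{equation}\label{BO}
\partial_tu=\partial_x(|D|u-u^2),\qquad u(0)=\phi,\qquad D=-i\partial_x .
\end{equation}
The function $-2u(t,-x)$ solves the equation as normalized in \cite{IK1,IK2}. For real data the problem is globally well-posed in $L^2$ \cite{IK1} and in $H^s$, $s>-1/2$ \cite{KLV}. Soliton resolution for real data was proved by Gassot, G\'erard and Miller \cite{GGM1} under a decay assumption, and in a modified form in $L^2$ by Frank and Read \cite{FR}. For complex data the conservation laws are not coercive and the Lax operator is not self-adjoint. Ionescu and Kenig \cite{IK2} solved \eqref{BO} on the time interval $[-1,1]$ for complex data that are small in a space $\widetilde H^0\supset L^1\cap L^2$. Our purpose is to find out what complex solutions do afterwards, and to do so for large data as well. Since $u(-t,-x)$ is also a solution, we consider only $t\geq0$.

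We begin with some definitions. Let $\Pi$ be the projection onto positive frequencies, and set $f_+=\Pi f$, $f_-=f-f_+$, $H^k_+=\Pi H^k$, $H^\infty=\bigcap_kH^k$. Let $W(t)=e^{t\partial_x|D|}$. The Lax operator is $L_\phi=D-T_\phi$ on $L^2_+$, where $T_\phi f=\Pi(\phi f)$. Let $\cS$ be the complex Schwartz space, and let
\[
Y=L^2(\R,\jb x^{-4}dx),\qquad \|\phi\|_*=\|\jb x^4\phi\|_{L^2},\qquad (f,g)=\int_\R fg\,dx .
\]
Given a kernel $N(x,y)$, we write $Nq=\int N(\cdot,y)q(y)\,dy$, and we denote by $N[\phi]$ the operator $g\mapsto N(\phi g)$ on $Y$. With $\Gamma=e^{i\pi/4}[0,\infty)$, three kernels will be used:
\begin{align}
K_{t,z}(x,y)&=\frac1{2\pi}\int_\Gamma\frac{e^{iw^2/(4t)+i(z-y)w/(2t)}}{w+x-y}\,dw,\qquad t>0,\ \im z\geq0,\label{defK}\\
G_\lambda(x,y)&=\frac1{2\pi}\int_0^\infty\frac{e^{i\xi(x-y)}}{\xi-\lambda}\,d\xi,\qquad\lambda\in\C\setminus[0,\infty),\notag\\
\Lambda(x,y)&=-\frac1{2\pi}\log|x-y|+\frac i4\sgn(x-y).\notag
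\end{align}
For $\phi\in\cS$ the corresponding operators are Hilbert--Schmidt. We define the regularized determinants
\[
\Delta(t,z;\phi)=\dett(1-K_{t,z}[\phi]),\qquad d(\lambda;\phi)=\dett(1-G_\lambda[\phi]),
\]
and, for real $x$, we set $\Delta_+(t,x)=\Delta(t,x;\phi)$ and $\Delta_-(t,x)=\overline{\Delta(t,x;\bar\phi)}$. The zeros of $d$ in $\C\setminus[0,\infty)$ are the eigenvalues of $L_\phi$ in this set. The function $d$ has boundary values $d(\lambda\pm i0)$ for $\lambda>0$.

Our first theorem says what blow-up means and how to detect it.

\begin{theorem}\label{thm1}
Assume $\phi\in\cS$. Let $T_*$ be the infimum of the times $t>0$ at which $\Delta_+\Delta_-$ has a real zero, with $T_*=\infty$ if there are none.

(a) We have $T_*>0$, and
\begin{equation}\label{formula}
u(t)=W(t)\phi+i\partial_x\log\big(\Delta_+(t,\cdot)/\Delta_-(t,\cdot)\big)
\end{equation}
defines a solution of \eqref{BO} in $C([0,T_*):H^\infty)$. Any solution in $C([0,T]:H^\infty)$ satisfies $T<T_*$ and agrees with $u$.

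(b) If $T_*<\infty$ then $\|u(t)\|_{L^2}\to\infty$ as $t\to T_*$.

(c) If $T_*<\infty$ and $\phi$ has compact support, then for $t$ close to $T_*$
\[
u(t,x)=\sum_j\frac i{x-p_j(t)}-\sum_k\frac i{x-q_k(t)}+r(t,x).
\]
The sums are finite, $\im p_j<0<\im q_k$, the poles converge to real points as $t\to T_*$, and $r(t)$ converges in $H^\infty$.
\end{theorem}

Suppose that $\lambda<0$ is a simple zero of $d$. Let $\psi$ and $\overline{\widetilde\psi}$ be eigenfunctions of $L_\phi$ and $L_{\bar\phi}$ for this eigenvalue. Lemma \ref{lemsol} shows that the number
\begin{equation}\label{gamma}
\gamma(\lambda)=\frac12\Big(\frac{(x\phi,\psi)}{(\phi,\psi)}+\frac{(x\phi,\widetilde\psi)}{(\phi,\widetilde\psi)}\Big)
\end{equation}
is well defined. We call $\phi\in\cS$ \emph{regular} if the following hold:
\begin{itemize}
\item[(R1)] $d(\lambda\pm i0)\neq0$ for all $\lambda>0$;
\item[(R2)] each negative zero $\lambda$ of $d$ is simple, and $|\im\gamma(\lambda)|\neq1/(2|\lambda|)$;
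\item[(R3)] $1-(\Lambda+k_0)[\phi]$ is invertible for some constant $k_0\in\C$.
\end{itemize}
The solitons of \eqref{BO} are $Q_\lambda(x+2\lambda t)$, $\lambda<0$, where
\[
Q_\lambda(x)=\frac{4|\lambda|}{1+4\lambda^2x^2}=\frac i{x-i/(2\lambda)}-\frac i{x+i/(2\lambda)} .
\]
Our main result has no smallness assumption.

\begin{theorem}\label{thm2}
Assume $\phi\in\cS$.

(a) If $L_\phi$ has a non-real eigenvalue, then $T_*<\infty$. The same holds if $d$ has a simple zero $\lambda<0$ with $|\im\gamma(\lambda)|>1/(2|\lambda|)$.

(b) If $\phi$ is regular and $T_*=\infty$, then $d$ has finitely many zeros $\lambda_1,\dots,\lambda_n$, all negative, and there is $\omega\in L^2$ such that
\begin{equation}\label{resol}
\lim_{t\to\infty}\Big\|u(t)-\sum_{j=1}^nQ_{\lambda_j}\big(x+2\lambda_jt-\gamma(\lambda_j)\big)-W(t)\omega\Big\|_{L^2}=0 .
\end{equation}

(c) There is an open dense subset of $\cS$ on which every datum is regular and $d$ has no negative zero. For these data the solution either blows up or \emph{scatters}, which means that \eqref{resol} holds with $n=0$.
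\end{theorem}

For small data the outcome can be computed. Define the renormalized mass
\[
\mu=\big(\phi,(1-\Lambda[\phi])^{-1}1\big)=\int\phi-\frac1{2\pi}\iint\log|x-y|\,\phi(x)\phi(y)\,dxdy+O(\|\phi\|_*^3),
\]
and the universal constant
\[
\Theta_*=\max_{b\in\R}\Big|\int_{-\infty}^be^{iv^2}dv\Big|^2 .
\]
This is the intensity of the brightest fringe in Fresnel diffraction at an edge. Numerically $\Theta_*\approx1.37\pi$; we use only $\Theta_*>\pi$.

\begin{theorem}\label{thm3}
There are constants $\epsilon_0,C>0$ with the following property. Assume $\phi\in\cS$ and $\|\phi\|_*\leq\epsilon_0$. If $\mu\neq0$, write $2\pi/\mu=\alpha+i\theta$ and $\delta=e^{-1/|\mu|}$.

(a) If $\re\mu\leq0$, or if $|\theta|\geq\Theta_*+\delta$, the solution is global and scatters.

(b) If $\re\mu>0$ and $\delta\leq|\theta|\leq\Theta_*-\delta$, the solution blows up, and
\[
C^{-1}e^{2\alpha}/|\theta|\leq T_*\leq Ce^{2\alpha}/|\theta| .
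\]

(c) If $\re\mu>0$ and $|\theta|<\delta$, then $L_\phi$ has exactly one eigenvalue outside $[0,\infty)$. The solution is global if and only if this eigenvalue is real, and then \eqref{resol} holds with $n=1$.

(d) If $\re\mu>0$ and $\big||\theta|-\Theta_*\big|<\delta$, the solution either blows up or scatters.
\end{theorem}

Thus small solutions blow up in a horn in the $\mu$-plane, bounded by two circles tangent to the real axis at the origin. The real data with positive mass lie on the axis of this horn. We do not describe the global solutions whose data are large and not regular, and we do not locate the threshold inside the layer (d).

We now comment on related work and on the proofs. Exact solutions of \eqref{BO} with moving poles are classical \cite{CLP}, and the formula for $Q_\lambda$ with complex $\lambda$ already gives one that blows up. Its integral is $2\pi$, so it is not small in $L^1$ or in $\widetilde H^0$. Blow-up of complex solutions of related dispersive equations is studied in \cite{Bi,BW}. On the circle, the Birkhoff map extends to small complex data of mean zero \cite{GKT}. We know of no earlier result on the long-time behavior of general complex solutions on the line, even small ones. For small real data, a time scale $e^{c/\epsilon}$ appears in the decay theorem of Ifrim and Tataru \cite{IT}.

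Our starting point is G\'erard's explicit formula \cite{Ge}. We extend it to complex solutions and convert it into \eqref{formula}. This has the shape of Hirota's substitution \cite{Ma}. Finite determinant formulas for real rational data were found in \cite{BGGM}, and a perturbation determinant of $L_\phi$ was used for conservation laws in \cite{Ta}. The basic observation is that $\Delta(t,-2t\lambda)\to d(\lambda)$ as $t\to\infty$. A non-real eigenvalue therefore puts a zero of $\Delta$ in the upper half-plane at large times, and this zero must have crossed the real axis. As in \cite{GGM1}, we identify the solitons and the radiation along the rays $x=-2t\lambda$. The weak limits found there are made strong by the $L^2$ conservation law, which is useless here, so we prove pointwise bounds on the whole line instead. For small data, a rank-one logarithmic term dominates $K_{t,z}$ and leaves a single scalar equation. The corresponding logarithm in $G_\lambda$, and the exponentially small eigenvalue it produces, are known from \cite{KM,PS,Wu}. A Fresnel profile in the region $|x|\lesssim\sqrt t$ was found for real rational data in \cite{GGM2}.

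Section \ref{sec2} contains the estimates on the kernels and the determinant. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in sections \ref{sec3}, \ref{sec4} and \ref{sec5}. Section \ref{sec6} gives two families of examples.

\section{The kernels and the determinant}\label{sec2}

We write $\hat f(\xi)=\int e^{-ix\xi}f\,dx$ and $\ell(s)=\log(1+1/|s|)$, so that $\ell(s)\leq C|s|^{-1/4}$. Euler's constant is $\gamma_E$, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm on $Y$. Directly from the definition of this norm,
\begin{equation}\label{HS}
|N(x,y)|\leq\jb x\jb y^2(1+|x-y|^{-1/4})\quad\Longrightarrow\quad\|N[\phi]\|_2\leq C\|\phi\|_* .
\end{equation}

We use the following standard facts; see \cite[Chapter 9]{Si}. The maps $A\mapsto\dett(1-A)$ and $A\mapsto\Adj(A)=\dett(1-A)(1-A)^{-1}$ extend to entire functions on the Hilbert--Schmidt class, bounded and Lipschitz on bounded sets. The determinant vanishes exactly when $1-A$ is not invertible. It is invariant under similarity, and it equals $1$ for Volterra operators. Its differential at $A$ is
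\begin{equation}\label{diff}
B\mapsto-\tr\big(\Adj(A)AB\big).
\end{equation}
If $1-N[\phi]$ is invertible, let $g_N=(1-N[\phi])^{-1}1$ and $m(N)=(\phi,g_N)$. Adding a constant $k$ to $N$ is a rank-one perturbation, and
\begin{equation}\label{rank1}
\begin{split}
&\dett(1-(N+k)[\phi])=\dett(1-N[\phi])\,e^{k\int\phi}\,(1-km(N)),\\
&g_{N+k}=g_N/(1-km(N)).
\end{split}
\end{equation}
Transposing $N$ does not change the traces of the powers of $N[\phi]$, hence changes neither the determinant nor $m(N)$. Since $\overline{G_\lambda(x,y)}=G_{\bar\lambda}(y,x)$ and $\overline{\Lambda(x,y)}=\Lambda(y,x)$, we get
\begin{equation}\label{sym}
d(\lambda;\bar\phi)=\overline{d(\bar\lambda;\phi)},\qquad\mu(\bar\phi)=\overline{\mu(\phi)} .
\end{equation}
Also, \eqref{gamma} is conjugated when $\phi$ is. So $\bar\phi$ is regular whenever $\phi$ is.

For $b\in\C$ and $\sigma\in\R\setminus\{0\}$ define
\[
\cE(b)=\int_\Gamma e^{i(w^2-2bw)}dw,\qquad\cK(b,\sigma)=\frac1{2\pi}\int_\Gamma\frac{e^{i(w^2-2bw)}}{w-\sigma}\,dw,
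\]
\[
F(b)=\lim_{r\to0}\Big(\int_{\Gamma\cap\{|w|>r\}}e^{i(w^2-2bw)}\frac{dw}w+\log r\Big)-\frac{i\pi}4 .
\]
For real $b$ let $\Theta(b)=|\cE(b)|^2=|\int_{-\infty}^be^{iv^2}dv|^2$.

\begin{lemma}\label{lemF}
For real $b$ we have $F'=-2i\cE$, $\im F=-\Theta$, $F(b)=-\log\jb b+O(1)$, and
\begin{equation}\label{Esum}
\cE(b)+\cE(-b)=\sqrt\pi\,e^{i\pi/4-ib^2}.
\end{equation}
As $b\to-\infty$,
\begin{equation}\label{Fasy}
\cE(b)=(2ib)^{-1}+O(|b|^{-3}),\qquad F(b)=-\log(2|b|)-\gamma_E+O(b^{-2}).
\end{equation}
Moreover $\Theta(b)\approx\jb b^{-2}$ for $b\leq0$ and $\Theta(b)\approx1$ for $b\geq0$. The maximum $\Theta_*$ exceeds $\pi$ and is attained at some $b_*>0$.
\end{lemma}

\begin{proof}
Identity \eqref{Esum} is the Gaussian integral. To get \eqref{Fasy}, replace $e^{iw^2}$ by $1+O(|w|^2)$ on $\Gamma$. The formula for $F'$ is immediate, and integrating it with \eqref{Esum} and \eqref{Fasy} gives the bound on $F$. Since $\cE'=1-2ib\cE$, we have $\Theta'=2\re\cE=-\im F'$. Also $\Theta(0)=\pi/4=-\im F(0)$. Hence $\im F=-\Theta$.

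For $b\leq0$ we have $|\cE(b)|\leq\sqrt\pi/2$ and $\im\cE(b)=\int_0^\infty\frac{\sin r}{2\sqrt{r+b^2}}\,dr>0$. Together with \eqref{Esum} and \eqref{Fasy}, this gives the two-sided bounds. Finally, as $b\to+\infty$, $\Theta(b)=\pi+\sqrt\pi\,b^{-1}\cos(b^2+c)+O(b^{-2})$ for a constant $c$.
\end{proof}

\begin{lemma}\label{lemK}
(a) If $\im b\leq0$, then $|\cE(b)|\leq C$ and $|\cK(b,\sigma)|\leq C+C\ell(\jb b\sigma)$.

(b) If $b\in\R$ and $\sigma\ne b$, then
\[
\big|\cK(b,\sigma)+i\mathbf 1_{0<\sigma<b}\,e^{i(\sigma^2-2b\sigma)}\big|\leq C\ell(\jb b\sigma)+C\jb{b-\sigma}^{-1}.
\]

(c) If $b\in\R$, then $\big|2\pi\cK(b,\sigma)-F(b)+\log|\sigma|+\frac{i\pi}2\sgn\sigma\big|\leq C(\jb b|\sigma|)^{1/2}$.
\end{lemma}

\begin{proof}
At $w=\pm re^{i\pi/4}$ we have
\[
|w-\sigma|\geq c(r+|\sigma|),\qquad|e^{i(w^2-2bw)}|=e^{-r^2\pm\sqrt2\,r(\re b+\im b)} .
\]
Hence $|\cK|\leq C\ell(\jb b\sigma)$ and $|\cE|\leq C$ in the sector $-\pi\leq\arg b\leq-\pi/3$. This proves (b) for $b\leq0$.

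For $b>0$, deform $\Gamma$ into the ray $-\Gamma$ followed by the line $b+e^{i\pi/4}\R$. The pole is crossed exactly when $0<\sigma<b$, so
\begin{equation}\label{deform}
\cK=\frac1{2\pi}\int_{-\Gamma}\frac{e^{i(w^2-2bw)}}{w-\sigma}\,dw-i\mathbf 1_{0<\sigma<b}\,e^{i(\sigma^2-2b\sigma)}+\frac{e^{-ib^2}}{2\pi}\int_\R\frac{e^{i\pi/4}e^{-r^2}\,dr}{re^{i\pi/4}+b-\sigma}.
\end{equation}
The first term is $O(\ell(\jb b\sigma))$. In the last term, add the values at $r$ and $-r$. With $a=b-\sigma$, the result is at most $C\int_0^\infty e^{-r^2}|a|(a^2+r^2)^{-1}dr\leq C\jb a^{-1}$. This proves (b).

For (a) only the sector $-\pi/3\leq\arg b\leq0$ remains. There we apply the Phragm\'en--Lindel\"of principle to $\cE$ and to $\cK(b,\sigma)/\log\big(e+((1+ib)|\sigma|)^{-1}\big)$. These functions have order at most $2$, the opening is less than $\pi/2$, and the denominator has modulus comparable to $1+\ell(\jb b\sigma)$.

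The left side of (c) tends to $0$ as $\sigma\to0$, by the definition of $F$. Integration by parts gives
\[
2\pi\partial_\sigma\cK+\sigma^{-1}=2i\cE(b)+4\pi i(\sigma-b)\cK .
\]
Integrating this and using (a) proves (c) when $\jb b|\sigma|\leq1$. When $\jb b|\sigma|\geq1$, the left side of (c) is at most $C+\log(\jb b|\sigma|)$.
\end{proof}

A change of variables gives
\[
K_{t,z}(x,y)=\cK\Big(\frac{y-z}{2\sqrt t},\frac{y-x}{2\sqrt t}\Big).
\]
We also define
\[
S_{t,z}(y)=\frac1{2\pi\sqrt t}\,\cE\Big(\frac{y-z}{2\sqrt t}\Big),\qquad\rho(t,z)=\frac1{\sqrt t}+\frac{|z|}{1+t},
\]
\begin{equation}\label{defk}
2\pi k(t,z)=\log(2\sqrt t)+F\Big(-\frac z{2\sqrt t}\Big),\qquad2\pi k(\lambda)=-\log(-\lambda)-\gamma_E .
\end{equation}
In statements about $G_\lambda$ we allow the boundary values $\lambda\pm i0$, $\lambda>0$. A positive $\lambda$ with no indication stands for $\lambda-i0$.

\begin{lemma}\label{lemop}
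(a) If $\im z\geq0$ and $\rho=\rho(t,z)$, then $|S_{t,z}|\leq Ct^{-1/2}$ and
\begin{equation}\label{Kbd}
|K_{t,z}(x,y)|\leq C+C\ell\big(\rho(x-y)/\jb y\big),\qquad\|K_{t,z}[\phi]\|_2\leq C(1+\rho^{-1/4})\|\phi\|_* .
\end{equation}
The kernel $G_\lambda$ satisfies the same bounds with $\rho=|\lambda|$.

(b) Let $(N,\rho,k)$ be either $(K_{t,z},\rho(t,z),k(t,z))$ with $z$ real, or $(G_\lambda,|\lambda|,k(\lambda))$. If $\rho\leq1$, then
\begin{equation}\label{low}
N=k+\Lambda+R,\qquad\|R[\phi]\|_2\leq C\rho^{1/2}\|\phi\|_*,\qquad2\pi k=\log(1/\rho)+O(1).
\end{equation}

(c) As $t\to\infty$, $K_{t,-2t\lambda}[\phi]\to G_\lambda[\phi]$ in Hilbert--Schmidt norm, locally uniformly for $\im\lambda<0$ and locally uniformly for $\lambda\in\R\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $b=(y-z)/(2\sqrt t)$ and $\sigma=(y-x)/(2\sqrt t)$. Since $|z|/(1+t)\leq|y-z|/t+|y|/\sqrt t$,
\begin{equation}\label{bsig}
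\jb b|\sigma|\geq c\rho|x-y|/\jb y .
\end{equation}
So (a) for $K_{t,z}$ follows from Lemma \ref{lemK}(a) and \eqref{HS}. If $\rho\leq1$, then $t\geq1$. In that case $\jb b|\sigma|\leq C\rho\jb x\jb y^2$ and $|F(b)-F(-z/(2\sqrt t))|\leq C\rho|y|$. So (b) for $K_{t,z}$ follows from Lemmas \ref{lemF} and \ref{lemK}(c).

Next, $2\pi G_\lambda=e^\zeta E_1(\zeta)$, where $E_1$ is the exponential integral, $\zeta=i\lambda(x-y)$, and $\arg\zeta=\arg(-\lambda)-\frac\pi2\sgn(x-y)$. For $|\arg\zeta|\leq3\pi/2$, the function $e^\zeta E_1(\zeta)$ is bounded when $|\zeta|\geq1$, and it equals $-\gamma_E-\log\zeta+O(|\zeta|^{1/2})$. This gives (a) and (b) for $G_\lambda$.

For (c), by \eqref{Kbd} and dominated convergence, it suffices to treat fixed $x\neq y$. Near the negative axis,
\begin{equation}\label{Gray}
G_\lambda(x,y)=\frac1{2\pi}\int_\Gamma\frac{e^{-i\lambda w}}{w+x-y}\,dw,
\end{equation}
and we can pass to the limit in \eqref{defK}. Vitali's theorem extends the convergence to $\im\lambda<0$. For $\lambda>0$, the kernel $G_{\lambda-i0}$ is the integral \eqref{Gray} taken over $-\Gamma$, minus $i\mathbf 1_{x<y}e^{i\lambda(x-y)}$. These two pieces are the limits of the first two terms of \eqref{deform}, and the third term tends to $0$.
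\end{proof}

For $t\geq0$ define $J_{t,z}$ by
\[
\widehat{J_{t,z}f}(\xi)=i\mathbf 1_{\xi>0}\int_\xi^\infty e^{it(\eta^2-\xi^2)+iz(\eta-\xi)}\hat f(\eta)\,d\eta .
\]

\begin{lemma}\label{lemFour}
Assume either $q\in\cS$ and $\im z\geq0$, or $\|q\|_*<\infty$ and $\im z>0$. Then
\begin{equation}\label{Four}
K_{t,z}q=-2tJ_{t,z}q_+,\qquad(S_{t,z},q)=\frac1{2\pi}\int_0^\infty e^{it\eta^2+iz\eta}\hat q(\eta)\,d\eta=(W(t)q_+)(z).
\end{equation}
If $q\in\cS$, then $\|K_{t,z}q\|_{L^\infty}\leq C_qt$ and
\begin{equation}\label{parts}
\begin{split}
zK_{t,z}q&=K_{t,z}(xq-2tDq)+2tq_+,\\
z(S_{t,z},q)&=(S_{t,z},xq-2tDq)+\tfrac i{2\pi}\hat q(0).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Kbd} and approximation, it suffices to prove \eqref{Four} for $q\in C_c^\infty$ and $\im z>0$. Give $x$ a positive imaginary part, rotate $\Gamma$ onto $[0,\infty)$, and insert $(w+x-y)^{-1}=-i\int_0^\infty e^{i\xi(w+x-y)}d\xi$. Then integrate in $y$, substitute $w=2t(\eta-\xi)$, and let $\im x\to0$. The same rotation gives the formula for $S_{t,z}$. The $L^\infty$ bound holds because $\int_0^\infty\eta|\hat q(\eta)|\,d\eta<\infty$. Finally, \eqref{parts} is an integration by parts in $\eta$.
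\end{proof}

\begin{proposition}\label{propD}
Assume $\phi\in\cS$ and write $\Delta(t,z)=\Delta(t,z;\phi)$.

(a) For real $z$, $\Delta(t,z)\to1$ as $\rho(t,z)\to\infty$, uniformly for $\|\phi\|_*$ bounded. Set $\Delta(0,z)=\Delta(t,\infty)=1$. Then $\Delta$ is continuous on $[0,\infty)\times(\overline{\C_+}\cup\{\infty\})$ and holomorphic in $z\in\C_+$.

(b) At any point where $\Delta(t,z)\neq0$, with $g_{t,z}=(1-K_{t,z}[\phi])^{-1}1$,
\begin{equation}\label{logder}
i\partial_z\log\Delta=\big(S_{t,z}\phi,(1-K_{t,z}[\phi])^{-1}K_{t,z}\phi\big)=(S_{t,z}\phi,g_{t,z})-(W(t)\phi_+)(z).
\end{equation}
\end{proposition}

\begin{proof}
(a) Let $z$ be real. By Lemma \ref{lemK}(b) and \eqref{bsig}, $K_{t,z}$ is the sum of a kernel of modulus $\mathbf 1_{z<x<y}$ and a kernel bounded by
\[
C\rho^{-1/4}\jb y^{1/4}|x-y|^{-1/4}+C\jb{(x-z)/\sqrt t}^{-1}.
\]
The first kernel gives a Volterra operator with bounded Hilbert--Schmidt norm. The second gives an operator whose norm tends to $0$ if $t\to0$ or $|z|/(1+t)\to\infty$. This proves the first claim. By \eqref{Kbd}, $\Delta$ is continuous for $t>0$, and it is bounded and holomorphic in $z\in\C_+$ for each $t$. So it is the Poisson integral of its boundary values, and the remaining claims follow.

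(b) From \eqref{defK},
\[
\partial_zK_{t,z}(x,y)=iS_{t,z}(y)-\frac i{2t}(x-y)K_{t,z}(x,y).
\]
For real $z$, conjugate $K_{t,z}[\phi]$ by the unitary operator $e^{izx/(2t)}$. The $z$-derivative of the conjugated kernel is $ie^{izx/(2t)}S_{t,z}(y)e^{-izy/(2t)}$, which has rank one. So \eqref{diff} gives
\[
i\partial_z\Delta=\big(S_{t,z}\phi,\Adj(K_{t,z}[\phi])K_{t,z}\phi\big),\qquad z\in\R .
\]
The right side is holomorphic in $\C_+$ and continuous on the closure. Its primitive agrees with $i\Delta$ on $\R$ up to a constant, hence everywhere. This proves the first equality in \eqref{logder}. The second follows from \eqref{Four}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

We first show that any smooth complex solution is given by \eqref{formula}. The algebraic identities below come from \cite{Ge}; see also \cite{KLV}. We arrange the argument so that it does not use self-adjointness.

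\begin{proposition}\label{propU}
Assume $\phi\in\cS$, and let $u\in C([0,T]:H^\infty)$ solve \eqref{BO}. For $0<t\leq T$, the function $\Delta(t,\cdot\,;\phi)$ has no zero in $\overline{\C_+}$, and $u_+(t)=W(t)\phi_++i\partial_x\log\Delta_+(t,\cdot)$.
\end{proposition}

\begin{proof}
Let $\mathcal D^k$ be the space of $f\in H^k_+$ with $\jb\xi^{k-1}\hat f'\in L^2(0,\infty)$. On $\mathcal D^1$ define $\widehat{X^*f}=i\hat f'$ on $(0,\infty)$ and $I_+f=\hat f(0+)$. Let
\[
L=L_{u(s)},\qquad P=i\big(D^2-2DT_u+2T_{Du_+}\big).
\]
As operators on $\mathcal D^4$, and for complex $u$,
\begin{equation}\label{Lax}
\partial_sL=[P,L],\qquad[X^*,P]=-2L,\qquad I_+P=0;\qquad\text{also}\quad\partial_su_+=Pu_+ .
\end{equation}
Indeed, expanding the commutator gives
\[
[P,L]=-iT_{D|D|u}+2i(T_{Du_-}T_u+T_uT_{Du_+})=-iT_{D|D|u}+2iT_{uDu}=-T_{\partial_su}.
\]
The second identity follows from $[X^*,D]=i$ and $[X^*,T_a]f=\frac i{2\pi}(I_+f)a_+$. The third holds because $I_+$ vanishes on derivatives and on products of two functions in $L^2_+$. The last follows from $\Pi(u^2)=2T_uu_+-u_+^2$.

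Fix $t$, and let $r=t-s$ for $s\in[0,t]$. If $\im z>0$, then $J_{r,z}$ is the inverse of $X^*-2rD-z$, and its norm on each $H^k_+$ is at most $1/\im z$. Each $r$-derivative of $J_{r,z}$ costs two $x$-derivatives. So, for $\im z$ large, the operator $M=X^*-2rL-z$ is injective on $\mathcal D^1$, and the equation
\[
f=J_{r,z}(u_+-2rT_uf)
\]
has a solution $f\in C([0,t]:H^{10}_+)\cap C^1([0,t]:H^4_+)$. Then $Mf=u_+$, which shows that $f\in C^1([0,t]:\mathcal D^4)$. By \eqref{Lax}, $\partial_sM=2L-2r[P,L]=[P,M]$. Differentiating $Mf=u_+$ gives $M(\partial_sf-Pf)=0$. Hence $\partial_sf=Pf$, and $I_+f(s)$ is constant.

At $s=t$ we have $I_+f=2\pi i\,u_+(t,z)$. At $s=0$ let $g=1-2tf$. Then $f=J_{t,z}\Pi(\phi g)$, so \eqref{Four} gives $g=1+K_{t,z}[\phi]g$ and $I_+f=2\pi i(S_{t,z}\phi,g)$. Since $\Delta\neq0$ for large $\im z$, \eqref{logder} shows that
\[
i\partial_z\Delta=\big(u_+(t,z)-(W(t)\phi_+)(z)\big)\Delta
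\]
for such $z$, and therefore in all of $\C_+$. The coefficient is continuous on $\overline{\C_+}$, so $\Delta$ has no zero there.
\end{proof}

Since $\bar u$ solves \eqref{BO} with datum $\bar\phi$, the proposition also determines $u_-$. This proves the uniqueness statement in (a).

\emph{Existence.} By Proposition \ref{propD}(a), $T_*>0$, and the infimum is attained if it is finite. For $t<T_*$ the winding number of $\Delta(t,\cdot)$ along $\R$ is constant, hence zero. Therefore
\begin{equation}\label{nozero}
\Delta(t,\cdot\,;\phi)\text{ and }\Delta(t,\cdot\,;\bar\phi)\text{ have no zero in }\overline{\C_+}\text{ for }t<T_* .
\end{equation}
Translating and rescaling the kernel gives, for real $x$ and $a$,
\begin{equation}\label{cov}
\Delta(t,x+a;\phi)=\Delta(t,x;\phi(\cdot+a)),\qquad\Delta(t,0;\phi)=\Delta\big(1,0;\sqrt t\,\phi(\sqrt t\,\cdot)\big).
\end{equation}
Hence $\Delta_\pm$ are smooth in $(t,x)$ for $t>0$, and all their derivatives are entire functions of $\phi$.

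Let $v_\pm=W(t)\phi_\pm\pm i\partial_x\log\Delta_\pm$. Fix $T<T_*$, and let $0<t\leq T$ and $z\in\R$. The operators $K_{t,z}[\phi]$ are uniformly bounded in Hilbert--Schmidt norm, and $|\Delta|\geq c$. So the operators $B=(1-K_{t,z}[\phi])^{-1}$ are uniformly bounded. By \eqref{logder} and \eqref{cov}, $\partial_z^{j+1}\log\Delta$ is a finite linear combination of terms
\[
\big(S_{t,z}\phi_1,\;BK_{t,z}[\phi_2]\,B\cdots K_{t,z}[\phi_{l-1}]\,BK_{t,z}\phi_l\big),
\]
where the $\phi_i$ are derivatives of $\phi$. Lemma \ref{lemFour} gives $\|K_{t,z}\phi_l\|_{L^\infty}\leq Ct\jb z^{-1}$. Thus
\begin{equation}\label{decay}
|\partial_z^{j+1}\log\Delta(t,z)|\leq C_j\,t^{1/2}\jb z^{-1},\qquad j\geq0 .
\end{equation}
It follows that $v_\pm\in C([0,T]:H^\infty)$ and $v_\pm(0)=\phi_\pm$. By \eqref{nozero}, $\log\Delta$ is bounded and holomorphic in $\C_+$. So $v_+$ has only positive frequencies, and likewise $v_-$ has only negative ones.

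It remains to prove the pointwise identity
\begin{equation}\label{pointeq}
\partial_t(v_++v_-)=\partial_x\big(Dv_+-Dv_--(v_++v_-)^2\big).
\end{equation}
Fix $(t,x)$, and replace $\phi$ by $\re\phi+s\im\phi$ with $s\in\C$. For real $s$, equation \eqref{BO} has a solution in $C(\R:H^\infty)$ by \cite{ABFS}. Proposition \ref{propU} then shows that $\Delta_\pm\neq0$ and that \eqref{pointeq} holds. Both sides of \eqref{pointeq} are meromorphic in $s$, so the identity also holds at $s=i$. This proves (a).

\emph{Blow-up.} Assume $T_*<\infty$. Replacing $\phi$ by $\bar\phi$ if necessary, we may assume $\Delta_+(T_*,x_0)=0$. Choose $x_1>x_0$ with $|\Delta_+(t,x_1)|\geq1/2$ for $t\leq T_*$. Then
\[
\log\frac1{2|\Delta_+(t,x_0)|}\leq(x_1-x_0)^{1/2}\big(\|u(t)\|_{L^2}+\|\phi\|_{L^2}\big),
\]
which proves (b).

If $\phi$ has compact support, \eqref{defK} shows that $\Delta(t,\cdot)$ is entire and depends continuously on $t>0$. So $\Delta(T_*,\cdot)$ has finitely many real zeros. For $t$ close to $T_*$, let $p_j(t)$ be the zeros near them, counted with multiplicity. They lie in the lower half-plane by \eqref{nozero}. Near the limiting zeros, $\partial_z\log\Delta-\sum_j(z-p_j(t))^{-1}$ is holomorphic and converges uniformly as $t\to T_*$. On the rest of the real line $|\Delta|\geq c$, so \eqref{decay} holds up to time $T_*$. The same argument applies to $\bar\phi$, and (c) follows. \qed

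\section{Proof of Theorem \ref{thm2}}\label{sec4}

By Lemma \ref{lemop}(c) and Proposition \ref{propD}(a),
\begin{equation}\label{limd}
\Delta(t,-2t\lambda)\to d(\lambda)\quad(t\to\infty),\qquad d(\lambda)\to1\quad(\lambda\to\pm\infty).
\end{equation}
The first limit is locally uniform in $\{\im\lambda<0\}$ and in $\R\setminus\{0\}$. The second is uniform for $\|\phi\|_*$ bounded. We need more precise information near $\lambda=0$ and near the negative zeros of $d$.

\begin{lemma}\label{lemlow}
Assume (R3). There is $\rho_0>0$ such that $d(\lambda)\neq0$ for $0<|\lambda|\leq\rho_0$, and $\|g_{t,z}\|_Y\leq C$ for real $z$ with $\rho(t,z)\leq\rho_0$. If $1-\Lambda[\phi]$ is invertible and $m(\Lambda)\neq0$, the same $\rho_0$ works in a neighborhood of $\phi$.
\end{lemma}

\begin{proof}
Write $N=(\Lambda+k_0+R)+(k-k_0)$ as in \eqref{low}. For small $\rho$, the operator $1-(\Lambda+k_0+R)[\phi]$ has a uniformly bounded inverse. The denominator in \eqref{rank1} equals
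\[
1-(k-k_0)m(\Lambda+k_0)+O\big(\rho^{1/2}\log(1/\rho)\big).
\]
As $\rho\to0$, it tends to $1$ if $m(\Lambda+k_0)=0$, and to infinity otherwise. In the second case the convergence is uniform near $\phi$.
\end{proof}

\begin{lemma}\label{lemsol}
Let $\lambda<0$ be a simple zero of $d$. Then $\gamma=\gamma(\lambda)$ is well defined. Let $p=\gamma+i/(2\lambda)$, $h=1/(2t)$ and $z=-2t\lambda+\zeta$. There is $c_0>0$ such that, for $t$ large, $\im\zeta\geq0$ and $h|\zeta|\leq c_0$,
\begin{align}
\Delta(t,z)&=-hd'(\lambda)(\zeta-p)+O(h^2\jb\zeta^2),\label{sol1}\\
\big(S_{t,z}\phi,\Adj(K_{t,z}[\phi])1\big)&=-ihd'(\lambda)+O(h^2\jb\zeta).\label{sol2}
\end{align}
\end{lemma}

\begin{proof}
Let $A=G_\lambda[\phi]$. We have $(1-A)\Adj(A)=\Adj(A)(1-A)=0$, and $\Adj(A)\neq0$ by \eqref{diff}. The kernel of $1-A$ is one-dimensional. Otherwise all rank-one perturbations of $1-A$ would be singular, and \eqref{diff} would force $\Adj(A)=0$. Hence
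\[
\Adj(A)f=(\phi\widetilde\psi,f)\,\psi,\qquad\psi=G_\lambda(\phi\psi),\qquad\widetilde\psi=G_\lambda^T(\phi\widetilde\psi).
\]
Since $G_\lambda^T=\overline{G_\lambda}$, these are the functions in \eqref{gamma}. By \eqref{diff}, the derivative of the determinant at $A$ in a direction $N[\phi]$ is $-(\phi\widetilde\psi,N(\phi\psi))$. It vanishes when $N=(f(x)-f(y))G_\lambda$ for a polynomial $f$. From \eqref{Gray},
\begin{equation}\label{dG}
\partial_\lambda G_\lambda=i(x-y)G_\lambda-\frac1{2\pi\lambda}.
\end{equation}
So $d'(\lambda)=(\phi,\psi)(\phi,\widetilde\psi)/(2\pi\lambda)$. In particular, the denominators in \eqref{gamma} are nonzero.

The numerator in \eqref{defK} equals $e^{-i\lambda w}e^{ih(w^2/2+(\zeta-y)w)}$. On $\Gamma$ the first factor has modulus $e^{-|\lambda w|/\sqrt2}$. If $h|y|\leq c_0$, the second has modulus at most $e^{2c_0|w|}$. Take $c_0=|\lambda|/8$ and expand the second factor to first order. This gives
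\[
K_{t,z}=G_\lambda+hN+O(h^2\jb\zeta^2\jb y^2),\qquad N=\frac i{2\pi}\int_\Gamma\frac{w^2/2+(\zeta-y)w}{w+x-y}\,e^{-i\lambda w}dw .
\]
If $h|y|>c_0$, then $1\leq Ch^2y^2$, and by \eqref{Kbd} the error is $O(h^2\jb y^3(1+\ell(x-y)))$. Since $\phi\in\cS$, we conclude that
\[
\big\|(K_{t,z}-G_\lambda-hN)[\phi]\big\|_2\leq Ch^2\jb\zeta^2,\qquad\|N[\phi]\|_2\leq C\jb\zeta .
\]
Polynomial division by $w+x-y$ gives
\[
N=(f(x)-f(y))G_\lambda-\frac1{4\pi\lambda}\Big(\frac i\lambda+x+y-2\zeta\Big),\qquad f(x)=\frac i2x^2-i\zeta x .
\]
Hence $-(\phi\widetilde\psi,N(\phi\psi))=d'(\lambda)(p-\zeta)$, which proves \eqref{sol1}.

The same expansion gives $S_{t,z}(y)=h/(2\pi i\lambda)+O(h^2\jb\zeta\jb y^2)$. Also $\Adj(K_{t,z}[\phi])=\Adj(A)+O(h\jb\zeta)$ and $(\phi,\Adj(A)1)=2\pi\lambda d'(\lambda)$. This proves \eqref{sol2}.
\end{proof}

\emph{Proof of (a).} Replacing $\phi$ by $\bar\phi$ does not change $T_*$. So, by \eqref{sym}, we may assume in the first case that $d$ has a zero with $\im\lambda<0$. By \eqref{limd}, $d\not\equiv0$. Hurwitz's theorem then shows that $\Delta(t,\cdot)$ has a zero in $\C_+$ for large $t$. In the second case we may assume $\im\gamma>1/(2|\lambda|)$, that is, $\im p>0$. Then \eqref{sol1} and Hurwitz's theorem give the same conclusion. In both cases $T_*<\infty$ by \eqref{nozero}.

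\emph{Proof of (b).} By part (a), (R1), \eqref{limd} and Lemma \ref{lemlow}, the zeros of $d$ are negative and finite in number. By (a) and (R2), the numbers $p_j=\gamma(\lambda_j)+i/(2\lambda_j)$ satisfy $\im p_j<0$. Define
\[
\widehat{\omega_+}(\lambda)=\mathbf 1_{\lambda>0}\,\big(e^{-i\lambda y}\phi,(1-G_{\lambda-i0}[\phi])^{-1}1\big).
\]
We will show that $\omega_+\in L^2$ and that
\begin{equation}\label{goal}
u_+(t)-\sum_j\frac i{x+2\lambda_jt-p_j}-W(t)\omega_+\longrightarrow0\quad\text{in }L^2 .
\end{equation}
Adding the conjugate of the same statement for $\bar\phi$ then gives \eqref{resol}.

Write $x=-2t\lambda$. By \eqref{logder}, $u_+(t,x)=(S_{t,x}\phi,g_{t,x})$. Let $\mathcal N\subset(-\infty,0)$ be a union of small disjoint intervals $|\lambda-\lambda_j|<c_1$.

First let $\lambda\in\mathcal N$, and write $x=-2t\lambda_j+\zeta$. If $c_1$ is small and $t$ is large, \eqref{sol1} gives $|\Delta|\geq ch\jb\zeta$. Dividing \eqref{sol2} by \eqref{sol1}, we find that $|u_+|\leq C\jb\zeta^{-1}$, and that $u_+\to i/(\zeta-p_j)$ for each fixed $\zeta$. By dominated convergence, $u_+-i/(\zeta-p_j)\to0$ in $L^2$ of the $j$-th region. Outside that region, the $L^2$ norm of $i/(\zeta-p_j)$ tends to $0$.

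Now let $\lambda\notin\mathcal N$, and define
\[
U_t(\lambda)=\sqrt{4\pi t}\;e^{it\lambda^2-i\pi/4}\,u_+(t,-2t\lambda).
\]
By \eqref{Esum} and \eqref{Fasy}, for $\lambda\neq0$,
\[
\sqrt{4\pi t}\;e^{it\lambda^2-i\pi/4}S_{t,-2t\lambda}(y)\to\mathbf 1_{\lambda>0}\,e^{-i\lambda y}
\]
pointwise and boundedly. With Lemma \ref{lemop}(c), this gives $U_t(\lambda)\to\widehat{\omega_+}(\lambda)$.

We claim that $|U_t(\lambda)|\leq C\jb\lambda^{-1}$ for all large $t$ and all $\lambda\notin\mathcal N$. For $|\lambda|\leq\rho_0/4$, this follows from Lemma \ref{lemlow}. For the other values of $\lambda$, we have $|\Delta|\geq c$ by \eqref{limd} and Proposition \ref{propD}(a). So $(1-K_{t,x}[\phi])^{-1}$ is uniformly bounded. Moreover, \eqref{parts} and \eqref{Kbd} give
\[
\|K_{t,x}\phi\|_Y\leq C|\lambda|^{-1},\qquad|(W(t)\phi_+)(x)|\leq Ct^{-1/2}|\lambda|^{-1}.
\]
The claim now follows from \eqref{logder}.

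Therefore $\omega_+\in L^2$, and $U_t\to\widehat{\omega_+}$ in $L^2(\R\setminus\mathcal N)$. Finally, the standard asymptotic formula for the free Schr\"odinger group is
\[
W(t)\omega_+=(4\pi t)^{-1/2}e^{i\pi/4-it\lambda^2}\,\widehat{\omega_+}(\lambda)+o_{L^2_x}(1),
\]
and its main term vanishes for $\lambda\in\mathcal N$. This proves \eqref{goal}.

\emph{Proof of (c).} Let $\mathcal G$ be the set of $\phi\in\cS$ such that $1-\Lambda[\phi]$ is invertible, $m(\Lambda)\neq0$, and $d(\lambda\pm i0)\neq0$ for all real $\lambda\neq0$. Such data are regular and have no negative zero. The set $\mathcal G$ is open by Lemma \ref{lemlow}, \eqref{limd}, \eqref{sym} and continuity.

For density, it suffices to show that if $\int\phi\neq0$, then $s\phi\in\mathcal G$ for almost every $s\in\C$. The first two conditions exclude only a discrete set of $s$. Let $f(\lambda,s)=d(\lambda\pm i0;s\phi)$. This function is entire in $s$, with $f(\lambda,0)=1$. By \eqref{dG}, which extends to the cut by continuation, $f$ and its $s$-derivatives are $C^1$ in $\lambda\in\R\setminus\{0\}$. Each zero of $f$ lies in a set $\{\partial_s^jf=0\neq\partial_s^{j+1}f\}$ with $j\geq0$. By the implicit function theorem, each of these sets is a countable union of $C^1$ graphs $s=s(\lambda)$. Their projections to the $s$-plane have measure zero. \qed

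\section{Proof of Theorem \ref{thm3}}\label{sec5}

Let $(N,\rho,k)$ be as in Lemma \ref{lemop}(b), and assume that $\epsilon_0$ is small. Then (R3) holds with $k_0=0$. If $\rho\geq1$, then $1-N[\phi]$ is invertible by \eqref{Kbd}. If $\rho\leq1$, then \eqref{low} and \eqref{rank1} show that
\begin{equation}\label{scalar}
1-N[\phi]\text{ is singular}\iff k\widetilde\mu=1,\qquad\text{where}\quad\widetilde\mu=m(\Lambda+R)=\mu+O(\epsilon_0^2\rho^{1/2}).
\end{equation}

Suppose that $k\widetilde\mu=1$. Since $|\widetilde\mu|\leq C\epsilon_0$, the number $2\pi k=\log(1/\rho)+O(1)$ is large. Hence $\mu\neq0$ and $2\pi/\mu=2\pi k+O(\rho^{1/2}\log^2\rho)$. It follows that $\rho\approx e^{-\alpha}$ and $2\pi/|\mu|=\alpha+O(1)$. Thus
\begin{equation}\label{nec}
1-N[\phi]\text{ is singular}\ \Longrightarrow\ \re\mu>0\ \text{ and }\ |2\pi k-\alpha-i\theta|\leq\delta/4 .
\end{equation}
In the other direction, assume $\re\mu>0$, $|\theta|\leq\Theta_*$, $\rho\leq1$ and $|2\pi\re k-\alpha|\leq1$. Then again $\rho\approx e^{-\alpha}$, so $\widetilde\mu\neq0$ and
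\begin{equation}\label{suff}
|2\pi/\widetilde\mu-\alpha-i\theta|\leq\delta/4 .
\end{equation}
Passing to $\bar\phi$ changes the sign of $\theta$. With $b=-z/(2\sqrt t)$, Lemma \ref{lemF} and \eqref{defk} give
\begin{equation}\label{imk}
\im2\pi k(t,z)=-\Theta(b)\in[-\Theta_*,0),\qquad\im2\pi k(\lambda)=-\arg(-\lambda)\in[-\pi,\pi].
\end{equation}

\emph{Proof of (a) and (d).} In both cases, \eqref{nec}, \eqref{imk} and $\Theta_*>\pi$ show that $d$ has no zeros, including on the two sides of the cut. So $\phi$ is regular, and by Theorem \ref{thm2}(b) a global solution scatters. In case (a), the same formulas show that $\Delta_\pm$ have no real zeros. Hence $T_*=\infty$.

\emph{Proof of (b).} We may assume $\theta<0$. Choose $b_1=-C|\theta|^{-1/2}$ such that $\Theta(b_1)\leq|\theta|/2$. For $(r,b)\in[\alpha-1,\alpha+1]\times[b_1,b_*]$, define $t$ and $z$ by
\[
\log(2\sqrt t)+\re F(b)=r,\qquad z=-2\sqrt t\,b .
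\]
Then $t\approx e^{2\alpha}\jb b^2$, $\rho\approx e^{-\alpha}$, and $2\pi k(t,z)=r-i\Theta(b)$. By \eqref{suff}, the continuous function $2\pi k-2\pi/\widetilde\mu$ is within $\delta/4$ of
\[
(r-\alpha)+i\big(|\theta|-\Theta(b)\big).
\]
Its real part has opposite signs on the sides $r=\alpha\pm1$. Its imaginary part is positive for $b=b_1$ and negative for $b=b_*$. By the Poincar\'e--Miranda theorem it has a zero. By \eqref{scalar}, $\Delta_+$ vanishes at the corresponding point, so $T_*\leq Ce^{2\alpha}/|\theta|$.

Conversely, at any real zero of $\Delta_\pm$, \eqref{nec} gives $\Theta(b)\leq2|\theta|$ and $t\approx e^{2\alpha}\jb b^2$. Since $\Theta(b)\geq c\jb b^{-2}$, it follows that $t\geq ce^{2\alpha}/|\theta|$.

\emph{Proof of (c).} Use $\nu=2\pi k(\lambda)$ as a coordinate on the slit plane. By \eqref{nec}, all zeros of $d$ lie in the disc $|\nu-\alpha-i\theta|<1$, which stays away from the cut. In this disc, \eqref{rank1} shows that $d$ is a nonvanishing holomorphic multiple of $\nu-2\pi/\widetilde\mu$. By \eqref{suff} and Rouch\'e's theorem, $d$ has exactly one zero $\lambda_1$. It is simple, and $|\lambda_1|\approx e^{-\alpha}$. If $\lambda_1$ is not real, Theorem \ref{thm2}(a) gives blow-up.

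Assume from now on that $\lambda_1<0$. Write $G_{\lambda_1}=k_1+\Lambda+R_1$ as in \eqref{low}. The eigenfunction is $\psi=g_{\Lambda+R_1}$, and $(\phi,\psi)=1/k_1$, $|(x\phi,\psi)|\leq C$. The same holds for $\bar\phi$. Hence $|\gamma(\lambda_1)|\leq C\alpha<1/(2|\lambda_1|)$, and $\phi$ is regular. By Theorem \ref{thm2}(b), it remains to prove that $T_*=\infty$. Since $\bar\phi$ satisfies the same hypotheses, it suffices to exclude real zeros of $\Delta_+$.

Suppose that $\Delta(t,z)=0$ with $z$ real. Let $k=k(t,z)$, $b=-z/(2\sqrt t)$, $\lambda=-z/(2t)$, and $\kappa=k-k_1$. By \eqref{nec}, $\Theta(b)\leq2\delta$, so $b$ is large and negative. Also by \eqref{nec}, $|\kappa|\leq\delta$. By Lemma \ref{lemF},
\[
2\pi\re\kappa=-\log(\lambda/\lambda_1)+O(b^{-2}),\qquad-2\pi\im\kappa=\Theta(b)\approx b^{-2}.
\]
Hence $\lambda\approx\lambda_1$ and
\begin{equation}\label{kappa}
|\kappa|\approx b^{-2}+|1-\lambda_1/\lambda|>0 .
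\end{equation}

We now estimate $R-R_1=K_{t,z}-G_{\lambda_1}-\kappa$. Let $s=x-y$, so that $K_{t,z}(x,y)=K_{t,z-y}(s,0)$. For $z'>0$, \eqref{defK} gives $|\partial_{z'}K_{t,z'}(s,0)|\leq C/z'$. We use this when $|y|\leq z/2$. When $|y|>z/2$, we use Lemma \ref{lemK}(a) and $z\geq\sqrt t\geq1$, which give
\[
|K_{t,z}(x,y)|+|K_{t,z}(s,0)|\leq C(1+\ell(s))\log(2+t)\leq C(1+\ell(s))\,y^2/z .
\]
Since $1/z=|\lambda|/(2b^2)$, we obtain in both cases
\begin{equation}\label{e1}
|K_{t,z}(x,y)-K_{t,z}(s,0)|\leq C|\lambda|b^{-2}\jb y^2(1+\ell(s)).
\end{equation}
Next, $\kappa$ is the limit of $K_{t,z}(s,0)-G_{\lambda_1}(s,0)$ as $s\to0$. Therefore
\[
K_{t,z}(s,0)-G_{\lambda_1}(s,0)-\kappa=-\frac1{2\pi}\int_\Gamma\big(e^{iw^2/(4t)-i\lambda w}-e^{-i\lambda_1w}\big)\frac{s\,dw}{w(w+s)} .
\]
With $r=|w|$, the integrand is at most $C(r^2/t+|\lambda-\lambda_1|r)e^{-c|\lambda|r}|s|^{1/2}r^{-3/2}$. By \eqref{kappa}, the integral is at most $C|\lambda s|^{1/2}|\kappa|$. Combining this with \eqref{e1} and \eqref{HS} gives $\|(R-R_1)[\phi]\|_2\leq C|\lambda_1|^{1/2}|\kappa|$.

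Both $K_{t,z}$ and $G_{\lambda_1}$ satisfy the scalar equation in \eqref{scalar}. Subtracting the two equations, we get
\[
c\alpha^{-2}|\kappa|\leq\Big|\frac1k-\frac1{k_1}\Big|=|m(\Lambda+R)-m(\Lambda+R_1)|\leq Ce^{-\alpha/2}|\kappa| .
\]
This is impossible, because $\alpha$ is large and $\kappa\neq0$. \qed

\section{Two examples}\label{sec6}

The first example exhibits the threshold $\Theta_*$. It also shows that blow-up can occur when there is no eigenvalue.

\begin{proposition}\label{ex1}
Let $\phi_0\in\cS$ be real with $\int\phi_0=2\pi$. Fix $a\in\R$, and let $\phi=(\epsilon+ia\epsilon^2)\phi_0$ with $\epsilon>0$ sufficiently small. If $|a|>\Theta_*$, the solution is global and scatters. If $0<|a|<\Theta_*$, it blows up, and $T_*\approx e^{2/\epsilon}$ with constants independent of $\epsilon$. If $\pi<|a|<\Theta_*$, then $L_\phi$ has no eigenvalue outside $[0,\infty)$.
\end{proposition}

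\begin{proof}
By \eqref{sym}, $\mu(s\phi_0)=2\pi s+O(s^2)$ has real Taylor coefficients. So $2\pi/\mu(s\phi_0)=1/s+c+O(s)$ with $c$ real. Hence $\alpha=1/\epsilon+O(1)$ and $\theta=-a+O(\epsilon)$. Now apply Theorem \ref{thm3}, together with \eqref{nec} and \eqref{imk}.
\end{proof}

These data tend to $0$ in $\cS$, hence in each of the spaces $\widetilde H^\sigma$ of \cite{IK2}. The solutions constructed there from smooth data are continuous with values in $H^\infty$, so they agree with ours by Theorem \ref{thm1}(a). Thus the interval $[-1,1]$ in \cite[Theorem 1.1]{IK2} cannot be replaced by $\R$, however small the data are.

The second example shows that global existence for real solutions that contain a soliton is destroyed by arbitrarily small complex perturbations.

\begin{proposition}\label{ex2}
Let $\phi\in\cS$ be real, and assume that $L_\phi$ has a negative eigenvalue. This holds in particular if $\int\phi>0$. Then the solution with datum $(1+i\epsilon)\phi$ blows up in finite time for every sufficiently small real $\epsilon\neq0$.
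\end{proposition}

\begin{proof}
By Hurwitz's theorem, $L_{(1+i\epsilon)\phi}$ has an eigenvalue $\lambda$ close to the given one. If $\psi$ is a corresponding eigenfunction, then
\[
\||D|^{1/2}\psi\|_{L^2}^2-\lambda\|\psi\|_{L^2}^2=(1+i\epsilon)\int\phi|\psi|^2 .
\]
If $\lambda$ were real, the left side would be positive, which is impossible. So Theorem \ref{thm2}(a) applies.

Finally, assume $\int\phi>0$, and let $\hat f_n(\xi)=2\pi(\xi\log n)^{-1}\mathbf 1_{[n^{-2},n^{-1}]}(\xi)$. Then $|f_n|\leq1$, $f_n\to1$ pointwise, and $\||D|^{1/2}f_n\|_{L^2}\to0$. So the quadratic form of $L_\phi$ is negative at $f_n$ for large $n$. Since the essential spectrum is $[0,\infty)$, there is a negative eigenvalue.
\end{proof}

\end{document}
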